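\documentclass[pra,onecolumn]{revtex4}
\usepackage{amssymb,amsmath}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Ex{\mathbb{E}}
\newcommand\Hh{\mathcal{H}}
\newcommand\E{\mathcal{E}}
\newcommand\A{\mathcal{A}}
\newcommand\Nn{\mathcal{N}}
\newcommand\eps{\varepsilon}
\newcommand\EGP{E^{\rm GP}}
\newcommand\ETF{E^{\rm TF}}
\newcommand\ITF{I^{\rm TF}}
\newcommand\Lt{L_{\rm tot}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Bogoliubov Correction to the Yrast Line of a Rapidly Rotating Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in the lowest Landau level with a contact interaction of
strength $g$, rotating at a frequency that lies $\omega$ below the trap
frequency. For all values of the parameters we prove that the ground state
energy differs from the Gross-Pitaevskii energy by at most a constant times
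$gN$. This raises the exponent in the relative error $(g/N\omega)^{1/10}$ of
Lieb, Seiringer and Yngvason to $1/2$. We then evaluate the difference. When
the number of vortices and the filling factor tend to infinity, at arbitrary
relative rates, it equals $-\kappa gN+o(gN)$, where $\kappa>0$ is the explicit
constant given by Bogoliubov theory for the triangular vortex lattice. We also
obtain the yrast energy up to $o(N)$ at every angular momentum
$N^{3/2}\ll L\ll N^2$. The main tool is a weak measurement of the Bose field.
The evaluation of the correction also uses the recently constructed sharp
Fourier minorant of the planar Gaussian.
\end{abstract}

\maketitle

\section{Introduction}

When a harmonically trapped Bose gas rotates almost as fast as the trap allows,
it spreads out in the plane of rotation and its particles settle in the lowest
Landau level (LLL). In suitable units, an {\it LLL function} is a function
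$u(z)=F(z)e^{-|z|^2/2}$ with $F$ entire. The square integrable ones form the
one-particle space $\Hh\subset L^2(\C,dz)$, where $dz$ is Lebesgue measure. The
projection onto $\Hh$ has the kernel
\begin{equation}
\Pi(z,z')=\pi^{-1}e^{z\bar z'-|z|^2/2-|z'|^2/2},\qquad
|\Pi(z,z')|=\pi^{-1}e^{-|z-z'|^2/2}.
\end{equation}
The angular momentum $L$ has the eigenfunctions
$\varphi_j=(\pi j!)^{-1/2}z^je^{-|z|^2/2}$, with eigenvalues $j=0,1,\dots$, and
$L+1=\Pi|z|^2\Pi$. A particle in the rotating frame has energy $\omega L$,
where $\omega>0$ is the trap frequency minus the rotation frequency. Short range
forces reduce to a contact interaction of strength $g>0$. See \cite{LeS} for a
derivation of this description and \cite{Coo} for its physics.

Lieb, Seiringer and Yngvason \cite{LSY} proved that Gross-Pitaevskii (GP) theory
gives the leading term of the ground state energy if there are many particles
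per vortex. Much has since been learned about GP theory itself. For many
vortices its energy has Thomas-Fermi (TF) form \cite{NR}, and the triangular
vortex lattice gives an upper bound on the coefficient \cite{ABN}. Using the
Gaussian minorant constructed in \cite{OAI}, Di Fratta and Slastikov \cite{DS1}
and Cheng \cite{Ch} recently showed that the triangular value is the exact one.
The next term of the GP energy and the crystallization of GP minimizers are
obtained in \cite{DS2}.

These results do not address the error of GP theory, for which the bound of
\cite{LSY} is the best one known to us. In the physics literature this error is
computed by applying Bogoliubov's approximation to the vortex lattice
\cite{SHM,KC}. That approximation has been justified in mean-field limits with a
fixed GP functional \cite{Se,LNSS}, and for the dilute gas without rotation
\cite{FS}. In the present problem the number of vortices diverges, the lattice
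has arbitrarily soft modes, and condensation is not known. We shall prove that
the approximation nevertheless gives the correct energy.

\section{Model and Main Results}

The Hamiltonian on $\otimes^N_{\rm symm}\Hh$ is
\begin{equation}
H=\omega\Lt+gI,\qquad \Lt=\sum_iL_i,\qquad I=\sum_{i<j}\delta_{ij},
\end{equation}
where $\langle\Psi|\delta_{12}|\Psi\rangle=\int|\Psi(z,z)|^2dz$ for two
particles. Its lowest eigenvalue is $E_0$. The operators $\Lt$ and $I$ commute,
and the yrast energy $I_0(N,L)$ is the lowest eigenvalue of $I$ in the sector
$\Lt=L$. The GP energy $\EGP$ is the minimum of
\begin{equation}
\E(u)=\omega\langle u|L|u\rangle+\frac g2\int|u|^4
\end{equation}
over $u\in\Hh$ with $\|u\|^2=N$. We use the parameters
\begin{equation}
M=(gN/\omega)^{1/2},\qquad \nu=N/M=(N\omega/g)^{1/2},
\end{equation}
which satisfy $\omega M=g\nu$ and $\omega M^2=gN$. Up to constants, $M$ is the
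number of vortices in the cloud and $\nu$ is the filling factor. The result of
\cite{LSY} is that $\EGP\geq E_0\geq\EGP[1-C(g/N\omega)^{1/10}]$ if $M$ is
bounded away from zero.

\medskip\noindent{\bf Theorem 1.} {\it There is a constant $C$ such that, for all
$N$, $\omega$ and $g$,}
\begin{equation}\label{T1}
\EGP\geq E_0\geq\EGP-CgN .
\end{equation}

For $M$ bounded away from zero $\EGP$ is of order $gN\nu$, so the relative error
in (\ref{T1}) is $C(g/N\omega)^{1/2}$. The next theorem shows that this exponent
is optimal and gives the coefficient.

Let $\Lambda$ be a triangular lattice with cell area $\pi$. Its spacing $d$
satisfies $d^2=2\pi/\sqrt3$. Let $Q$ be its Voronoi cell at the origin and
$\beta=\sum_{\lambda\in\Lambda}e^{-|\lambda|^2}\approx1.1596$ the Abrikosov
constant. Define
\begin{equation}\label{AB}
A_k=2\sum_{\lambda\in\Lambda}e^{-|k+\lambda|^2}-\beta,\qquad
B_k=\sum_{\lambda\in\Lambda}e^{-|k+\lambda|^2+2i\im(\lambda\bar k)},
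\end{equation}
\begin{equation}\label{kappa}
\kappa=\frac1{2\pi^2}\int_Q\Big(A_k-\sqrt{A_k^2-|B_k|^2}\Big)dk .
\end{equation}
We shall see that $A_k\geq|B_k|$. Since $B_0=\beta$ and $A_k$ has mean
$2-\beta$, we have $0<\kappa\leq(2-\beta)/2\pi$. The square root in
(\ref{kappa}) is, up to a factor, the frequency of the Tkachenko mode.

\medskip\noindent{\bf Theorem 2.} {\it If $M\to\infty$ and $\nu\to\infty$, then}
\begin{equation}\label{T2}
E_0=\EGP-\kappa\,gN+o(gN).
\end{equation}

No relation between $M$ and $\nu$ is assumed, so (\ref{T2}) holds in the whole
range $N^{-1}\ll g/\omega\ll N$. To make it more explicit, introduce the TF
quantities
\begin{equation}
\mu=\sqrt{2\beta/\pi}\;\omega M,\qquad
\rho(z)=\frac{(\mu-\omega|z|^2)_+}{g\beta},\qquad
\ETF=\tfrac23\mu N,\qquad \ITF(N,L)=\frac{2\beta}{9\pi}\frac{N^3}L .
\end{equation}
The density $\rho$ has integral $N$, and both $\omega\int|z|^2\rho$ and
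$\frac12g\beta\int\rho^2$ equal $\ETF/2$. Also
$\ETF=\min_L(\omega L+g\ITF(N,L))$. In our units,
\cite[Corollary~1.5]{DS2} states that $\EGP=\ETF-\omega N+o(\omega N)$ as
$M\to\infty$. Together with (\ref{T2}) this gives
$$
E_0=\sqrt{\frac{8\beta}{9\pi}}\,N\sqrt{Ng\omega}-\omega N-\kappa gN
+o(\omega N+gN).
$$

The ground state energy determines only the convex hull of the yrast line. The
following result concerns the line itself, in the range where $gN$ dominates
$\omega N$.

\medskip\noindent{\bf Theorem 3.} {\it If $L/N^{3/2}\to\infty$ and $L/N^2\to0$,
then}
\begin{equation}\label{T3}
I_0(N,L)=\frac{2\beta}{9\pi}\frac{N^3}{L}-\kappa N+o(N).
\end{equation}

Theorems 2 and 3 rely on one result from recent preprints, which we now state.
Theorem 1 is independent of it. We use the unitary Fourier transform
$\hat f(p)=\pi^{-1}\int f(z)e^{2i\im(z\bar p)}dz$.

\medskip\noindent{\bf (G)} {\it There is a real radial Schwartz function $f$ with
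$f(p)\leq e^{-|p|^2}$ and $\hat f(p)\geq0$ for all $p\in\C$. Both inequalities
are equalities on $\Lambda\setminus\{0\}$, and both are strict if
$|p|^2\notin d^2\Z$.}\medskip

Up to scaling, the inequalities and equalities are \cite[Theorem~1.2]{OAI}. The
strictness is deduced in \cite[Proposition~4.3]{Ch} from the estimates in
Secs.~4--6 of \cite{OAI}.

Our method differs from the substitution of c-numbers for low modes used in
\cite{LSY}. We split off a small fraction of the gas and measure it with
coherent states. Given the outcome, the remaining field is a c-number of size
$\sqrt\nu$ plus a fluctuation whose local moments are bounded uniformly in $M$
and $\nu$. This takes the place of condensation, and it leaves the commutation
relations almost unchanged. Conditioning on a partial measurement is an idea
from the de Finetti theorem of Brand\~ao and Harrow \cite{BH,Ro}. Its classical
counterpart with Gaussian noise is Eldan's stochastic localization \cite{El}.

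We must also show that the c-number field is locally a triangular lattice. Its
excess GP energy is only known to be $O(gN)$, which can be much larger than the
$o(\omega N)$ required in \cite{DS2}. We therefore prove local crystallization
for all states that minimize $\E$ to leading order. The proofs of (\ref{T1})
and (\ref{T2}) take nine steps, and (\ref{T3}) is proved in
Sec.~\ref{sec:yrast}.

\section{Derivation of the inequality (\ref{T1})}

\subsection{Step 1}

We begin with a priori bounds. Product states give $E_0\leq\EGP$. Take
$u=(N/J)^{1/2}\sum_{j<J}e^{i\vartheta_j}\varphi_j$ with $J=\lfloor M\rfloor+1$,
and average $\E(u)$ over the phases. Since $\sum_j|\varphi_j|^2=1/\pi$, we get
\begin{equation}\label{gpup}
\EGP\leq\tfrac12\omega MN+\frac{gN^2}{\pi M}\leq\omega MN=gN\nu .
\end{equation}
Thus (\ref{T1}) is trivial for $\nu<1$.

On Fock space, let $a_j$ annihilate $\varphi_j$ and put
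$\psi(z)=\sum_j\varphi_j(z)a_j$, so that $I=\frac12\int\psi^{\dagger2}\psi^2$.
Let $\mu_n=E_0(n)-E_0(n-1)$, at fixed $\omega$ and $g$. Take an $n$-particle
ground state with definite angular momentum and write
$n_j=\langle a_j^\dagger a_j\rangle$. Applying $a_j$ and $a_j^\dagger$ to it
gives trial states with $n-1$ and $n+1$ particles, whence
\begin{align}
\langle a_j^\dagger[a_j,H]\rangle&\leq\mu_nn_j,\label{remove}\\
\mu_{n+1}(n_j+1)\leq\langle a_j[H,a_j^\dagger]\rangle
&\leq\mu_nn_j+\omega j+2g\int|\varphi_j|^2\langle\psi^\dagger\psi\rangle .
\nonumber
\end{align}
The last two terms are the expectation of $[a_j,[H,a_j^\dagger]]$. For some
$j\leq M$ the integral is at most $n/\pi M$. Hence
$\mu_{n+1}\leq\max\{\mu_n,2\omega M\}$ for $n<N$. As $\mu_1=0$, we have
$\mu_N\leq2\omega M$.

From now on $\Psi$ is such a ground state for $n=N$, with angular momentum
$L_0$. Multiply (\ref{remove}) by $j$ and sum. The interaction contributes
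$g\langle\sum_{i<l}(L_i+L_l)\delta_{il}\rangle$, which is nonnegative because
$L_i+L_l$ commutes with $\delta_{il}$. So $\sum j^2n_j\leq2ML_0$. Since
$L_0^2\leq N\sum j^2n_j$, it follows that
\begin{equation}\label{apriori}
L_0\leq2MN,\qquad \sum_jj^2n_j\leq4M^2N .
\end{equation}
If $M<1/2$, then $L_0\leq\sum j^2n_j\leq2ML_0$ forces $L_0=0$. In that case
$E_0=gN(N-1)/4\pi$ and $\EGP\leq gN^2/4\pi$, so (\ref{T1}) holds. We may
therefore assume $M\geq1/2$ and $\nu\geq1$.

\subsection{Step 2}

Next we carry out the measurement. Only the modes $j\leq L_0$ are occupied in
$\Psi$, and we restrict attention to them. For each of them add an auxiliary
mode $\xi_j$, and let $\Phi$ be the product of $\Psi$ and the auxiliary vacuum.
For $0<\eta\leq1$ put
$$
\tilde a_j=a_j+\eta^{1/2}\xi_j,\qquad {\sf y}_j=a_j-\eta^{-1/2}\xi_j ,
$$
with associated fields $\tilde\psi(z)$ and ${\sf y}(z)$. Up to normalization
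these are two commuting families of Bose modes, with
$[\tilde a_j,\tilde a_j^\dagger]=1+\eta$ and
$[{\sf y}_j,{\sf y}_j^\dagger]=1+1/\eta$. The doubled Fock space is the tensor
product of their Fock spaces.

In the second factor, resolve the identity as $\int|y\rangle\langle y|dy$ with
coherent states, ${\sf y}(z)|y\rangle=y(z)|y\rangle$. Then
$\Phi_y=\langle y|\Phi\rangle$ is a vector in the first factor, and
$\|\Phi_y\|^2dy$ is a probability measure. We write $\Ex$ for its expectation
and $\langle\cdot\rangle_y$ for the state $\Phi_y/\|\Phi_y\|$.

Because $\xi_j\Phi=0$, the average $\Ex\langle\cdot\rangle_y$ of a normal
ordered polynomial in $\tilde\psi$ is the expectation in $\Psi$ of the same
polynomial in $\psi$. In particular $E_0=\Ex\langle\tilde H\rangle_y$, where
$\tilde H$ is $H$ written in terms of $\tilde\psi$.

Fix $z$ and let $c=\tilde\psi(z)-y(z)$. Integration over $y$ produces antinormal
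order in ${\sf y}$, and $(\tilde\psi-{\sf y})\Phi=0$. Therefore, for $s\in\C$,
$$
\Ex\langle e^{\bar sc^\dagger}e^{sc}\rangle_y
=\langle\Phi|e^{\bar s\tilde\psi^\dagger}e^{s\tilde\psi}
e^{-s{\sf y}}e^{-\bar s{\sf y}^\dagger}|\Phi\rangle
=e^{q|s|^2}\|e^{s(\tilde\psi-{\sf y})}\Phi\|^2=e^{q|s|^2},
$$
where $q=[{\sf y}(z),{\sf y}^\dagger(z)]\leq1/\eta$. Thus
$\Ex\langle c^{\dagger j}c^j\rangle_y\leq j!\,\eta^{-j}$. Now define
$$
m=\langle\tilde\psi\rangle_y\in\Hh,\quad b=\tilde\psi-m,\quad
\sigma=\langle b^\dagger b\rangle_y,\quad\alpha=\langle b^2\rangle_y,\quad
Y=\sigma+\langle b^{\dagger2}b^2\rangle_y^{1/2},
$$
all of which depend on $z$ and $y$. Note that $\sigma+|\alpha|\leq Y$. Since
$b=c-\langle c\rangle_y$, we have
$Y\leq4\langle c^\dagger c\rangle_y+\langle c^{\dagger2}c^2\rangle_y^{1/2}$, and
so $Y^4\leq C\langle(c^\dagger c)^4\rangle_y$. Normal ordering gives the basic
estimate
\begin{equation}\label{Y}
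\Ex\,Y(z)^4\leq C\eta^{-4}\qquad\text{for all }z .
\end{equation}

Let $w=1+|z|^2/M$. We have $|m|^2\leq\langle\tilde\psi^\dagger\tilde\psi\rangle_y$
and $|m|^4\leq\langle\tilde\psi^{\dagger2}\tilde\psi^2
+\tilde\psi^\dagger\tilde\psi\rangle_y$. By (\ref{gpup}) and (\ref{apriori}),
\begin{equation}\label{m}
\Ex\int w|m|^2\leq5N,\qquad\Ex\int|m|^4\leq3N\nu .
\end{equation}
Apply H\"older's inequality with exponents $2,4,4$ to the factors $w^{1/2}|m|$,
$|m|$ and $w^{-1/2}Y$. For every $K\geq0$ it yields
\begin{equation}\label{tail}
\Ex\int_{|z|^2\geq KM}|m|^2Y\leq C\eta^{-1}(1+K)^{-1/4}N .
\end{equation}

\subsection{Step 3}

We now expand the energy around $m$. Put $n=\|m\|^2$,
$\ell=\langle m|L|m\rangle$, $n'=\int\sigma$ and
$\ell'=\int(|z|^2-1)\sigma\geq0$. Since $\langle b\rangle_y=0$,
\begin{equation}\label{expand}
\langle\tilde H\rangle_y=\E(m)+\omega\ell'+g\int(\re\bar m^2\alpha+Z),
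\end{equation}
where $Z=\frac12\langle(2mb+b^2)^\dagger(2mb+b^2)\rangle_y$ satisfies
\begin{equation}\label{Z}
Z\geq0,\qquad Z\geq2|m|^2\sigma-2|m|Y^{3/2}.
\end{equation}

To compare $\E(m)$ with $\EGP$ we have to correct the norm of $m$. Let
$X=1-(n+n')/N$ and
$$
\Delta=(n/N)^2\big[\E(\sqrt{N/n}\,m)-\EGP\big]\geq0,
$$
with $\Delta=0$ if $m=0$. Then $1-n/N=X+n'/N$, and
\begin{equation}\label{norm}
\E(m)=\Delta+\EGP\frac{n^2}{N^2}+\omega\ell\Big(1-\frac nN\Big)
\geq\Delta+\EGP+(\omega\ell-2\EGP)\Big(X+\frac{n'}N\Big).
\end{equation}
For real $t_j$ we have $\sum t_j\tilde a_j^\dagger\tilde a_j\Phi
=\sum t_ja_j^\dagger a_j\Phi+\eta^{1/2}\sum t_j\xi_j^\dagger a_j\Phi$. The last
vector has squared norm $\eta\sum t_j^2n_j$. The choices $t_j=1$ and $t_j=j$
give
$$
\Ex X=0,\qquad\Ex X^2\leq1/N,\qquad\Ex(\ell+\ell'-L_0)^2\leq4M^2N .
$$
For $0<\eps\leq1/2$ we have
$\ell X\geq(\ell+\ell')\min\{X,\eps\}-\eps\ell'$ and
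$\min\{X,\eps\}\geq X-X^2/4\eps$. By Schwarz's inequality and (\ref{apriori}),
$$
\Ex\,\ell X\geq-\frac{L_0}{4\eps N}-2M-\eps\,\Ex\,\ell'
\geq-\frac{3M}\eps-\eps\,\Ex\,\ell' .
$$
Inserting this in (\ref{expand}) and (\ref{norm}), we obtain
\begin{equation}\label{master}
E_0-\EGP\geq\Ex\Big[\Delta+\int\big(V\sigma+g\re\bar m^2\alpha+gZ\big)\Big]
-\frac{3\omega M}\eps,
\end{equation}
with the potential
$$
V(z)=(1-\eps)\omega(|z|^2-1)+(\omega\ell-2\EGP)/N .
$$

By (\ref{gpup}), $V\geq-C\omega M$ everywhere, and $V\geq\omega M$ for
$|z|^2\geq CM$. Take $\eps=1/2$ and use (\ref{Y}), $Z\geq0$, and (\ref{tail})
with $K=0$. The result is
\begin{equation}\label{first}
0\geq E_0-\EGP\geq\Ex[\Delta+\omega Mn']-CgN/\eta .
\end{equation}
With $\eta=1$ this proves Theorem 1.

\section{Derivation of the formula (\ref{T2})}

\subsection{Step 4}

We first collect the facts about lattice states that are needed. The magnetic
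translations $(T_pu)(z)=e^{i\im(z\bar p)}u(z-p)$ satisfy
\begin{equation}\label{mag}
T_pT_q=e^{-i\im(p\bar q)}T_{p+q},\qquad
\Pi\,e^{2i\im(z\bar p)}\,\Pi=e^{-|p|^2/2}T_p\Pi .
\end{equation}
The following is standard theory of theta functions and the Zak transform
\cite{ABN,Fo}. The $T_\lambda$ with $\lambda\in\Lambda$ commute, and their joint
eigenspaces among LLL functions are one-dimensional. A joint eigenfunction $U$
has periodic modulus and one simple zero per cell, and $\Pi U=U$. Normalize it
so that $|U|^2$ has mean one, and put $U_k=T_kU$. Then
$$
v\mapsto v_k=\pi^{-1}\int\bar U_kv
$$
is unitary from $\Hh$ to $L^2(Q)$, with inverse $v=\pi^{-1}\int_Qv_kU_k\,dk$. We
write $\A$ for the set of all such $U$, for all orientations of $\Lambda$. It is
compact under locally uniform convergence and invariant under the $T_p$.
Whenever $U\in\A$ is given, $\Lambda$ and $Q$ are oriented accordingly.

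If $T_\lambda U=\epsilon_\lambda U$, then (\ref{mag}) gives the Fourier series
$$
\bar UU_k=\sum_\lambda\epsilon_{-\lambda}\,
e^{-|k+\lambda|^2/2+i\im(\lambda\bar k)}\,e^{2i\im(z(\bar k+\bar\lambda))}.
$$
Hence $(2|U|^2-\beta)|U_k|^2$ has mean $A_k$ and $\bar U^2U_kU_{-k}$ has mean
$B_k$. As the joint eigenspaces are one-dimensional,
$\Pi[(2|U|^2-\beta)U_k]=A_kU_k$ and $\Pi[U^2\bar U_k]=\bar B_kU_{-k}$. In
particular $\Pi(|U|^2U)=\beta U$, and for $v,v'\in\Hh$
\begin{equation}\label{bloch}
\int(2|U|^2-\beta)\bar vv'=\int_QA_k\bar v_kv'_k\,dk,\qquad
\int\bar U^2vv'=\int_QB_kv_kv'_{-k}\,dk .
\end{equation}

With $f$ from (G), put $h=e^{-|p|^2}-f+\hat f\geq0$. This function vanishes on
$\Lambda\setminus\{0\}$, and $h+\hat h=2e^{-|p|^2}$. Poisson summation gives
$h(0)=\beta$ and then $\sum_\lambda\hat h(k+\lambda)=\beta$. It also shows that
$\sum_\lambda f(k+\lambda)e^{2i\im(\lambda\bar k)}$ is unchanged when $f$ is
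replaced by $\hat f$. Therefore
$$
A_k=\sum_\lambda h(k+\lambda),\qquad
B_k=\sum_\lambda h(k+\lambda)e^{2i\im(\lambda\bar k)},
$$
so $A_k\geq|B_k|$. Both functions are even, and the Fourier series of $A_k$
shows that $A_k\geq4-3\beta>0$. Define $s_k>0$ and $t_k$ by
$2s_k^2=A_k+(A_k^2-|B_k|^2)^{1/2}$ and $t_k=\bar B_k/2s_k$. Then
\begin{equation}\label{st}
A_k=s_k^2+|t_k|^2,\qquad B_k=2s_k\bar t_k,\qquad|t_k|\leq s_k,\qquad
\kappa=\pi^{-2}\int_Q|t_k|^2dk .
\end{equation}

\subsection{Step 5}

This step concerns GP theory alone. For the upper bound we use the trial
function of \cite{ABN}. The estimate is stated at fixed angular momentum because
Sec.~\ref{sec:yrast} requires it.

Let $\zeta=(R^2-|z|^2)_+^{1/2}$ with $R$ large, and let
$u=\Pi(\zeta U)=\zeta U-v$, where
$$
v(z)=\int\Pi(z,z')(\zeta(z)-\zeta(z'))U(z')dz' .
$$
Since $\zeta^2$ has Lipschitz constant $2R$, we have $\zeta|v|+|v|^2\leq CR$,
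with Gaussian decay in $|z|-R$ outside the disc. We claim that
\begin{equation}\label{grand}
\int\Big[(|z|^2-R^2)|u|^2+\frac1{2\beta}|u|^4\Big]=-\frac\pi6R^6+O(R^4).
\end{equation}
If $P$ is smooth and periodic with mean zero, two integrations by parts give
$\int\zeta^4P=O(R^4)$. So the terms without $v$ yield
$-\frac12\int\zeta^4+O(R^4)$, which is the right side. The terms of second and
higher order in $v$ are $O(R^4)$. The linear term is $2\re\int\zeta^3\bar Fv$,
where $F=(1-|U|^2/\beta)U$. The inequality
$|4a^3(a-a')-(a^4-a'^4)|\leq3(a^2-a'^2)^2$, valid for $a,a'\geq0$, allows us to
replace $\zeta^3v$ by $\frac14(1-\Pi)(\zeta^4U)$ at a cost $O(R^4)$. As
$\Pi F=0$, what remains is $\frac12\int\zeta^4\bar FU=O(R^4)$. This proves
(\ref{grand}).

Apply the arithmetic-geometric mean inequality to the three positive quantities
$\int|z|^2|u|^2$, $\int|u|^4/2\beta$ and $\pi R^6/6-O(R^4)$, whose sum is
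$R^2\|u\|^2$. With $N'=\|u\|^2$ and $L'=\langle u|L|u\rangle$ we find
\begin{equation}\label{trial}
\tfrac12\int|u|^4\leq\ITF(N',L')\,(1+CN'/L'),\qquad
\|u\|_\infty^2\leq CN'^2/L' .
\end{equation}
Here we used that $L'/N'$ is asymptotic to $R^2/3$. This ratio is continuous in
$R$, and (\ref{trial}) is invariant under multiplication of $u$ by a constant.
Hence (\ref{trial}) can be achieved for any prescribed $N'$ and $L'$ with
$L'/N'$ large. In particular $\EGP\leq\ETF+C\omega N$ for large $M$.

For the lower bound we combine (G) with a self-duality, as is done on tori in
\cite{DS1,Ch}. For $u\in\Hh$ let $W(p)=\langle u|T_pu\rangle$. Then
\begin{equation}\label{dual}
\widehat{|u|^2}(p)=\pi^{-1}e^{-|p|^2/2}W(p),\qquad
W(s+p)W(s-p)=\frac1\pi\int e^{2i\im(q\bar p)}W(s+q)W(s-q)\,dq .
\end{equation}
The first formula is (\ref{mag}). The second follows from Moyal's identity
\cite{Fo},
$$
\frac1\pi\int\langle u_1|T_qu_2\rangle\langle u_3|T_{-q}u_4\rangle dq
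=\langle u_1|u_4\rangle\langle u_3|u_2\rangle,
$$
with $u_1,u_4=T_{\mp(s+p)/2}u$ and $u_3,u_2=T_{\mp(s-p)/2}u$. For $s=0$ it says
that $|W|^2$ is its own Fourier transform. Consequently
$$
\int|u|^4=\pi^{-2}\int e^{-|p|^2}|W|^2=\pi^{-2}\int h|W|^2 .
$$

Fix a smooth radial $\chi\geq0$ supported in the unit disc, with
$\int\chi^2=1$. For some $c>0$ we have $he^{|p|^2}\geq\beta(1-c|p|^2)$. Let
$\phi_0$ be a dilate of the probability density $\hat\chi^2$. Then
$\pi\hat\phi_0$ is a dilate of $\chi*\chi$, and we can choose the dilation so
that $|\pi\hat\phi_0|^2\leq(1-2c|p|^2)_+$. The continuous function
$h_1=he^{|p|^2}-\beta|\pi\hat\phi_0|^2$ is nonnegative and vanishes only where
$|p|^2\in d^2\Z$. For $\|u\|^2=N$ and $\bar\rho=\phi_0*|u|^2$ we obtain the
identity
\begin{equation}\label{ident}
\E(u)=\ETF-c'\omega N+\int(\omega|z|^2-\mu)_+\bar\rho
+\frac{g\beta}2\int(\bar\rho-\rho)^2+\frac g2\int h_1\big|\widehat{|u|^2}\big|^2,
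\end{equation}
where $c'=1+\int|z|^2\phi_0$. Thus, for large $M$,
\begin{equation}\label{gptf}
|\EGP-\ETF|\leq C\omega N .
\end{equation}

To describe approximate minimizers we use sliding windows, as in \cite{CLY}. For
$r\geq1$ put $\chi_x(z)=r^{-1}\chi((z-x)/r)$, so that
$\int\chi_x^2dz=\int\chi_x^2dx=1$. For $K\geq1$ define
\begin{equation}\label{D}
D(u)=\frac1N\int_{|x|^2\leq KM}\;\min_{U\in\A}\int\chi_x^2\,
\big|u-\sqrt{\rho(x)}\,U\big|^2dz\;dx .
\end{equation}
The disc of integration contains the support of $\rho$.

\medskip\noindent{\bf Lemma 1.} {\it Fix $r$ and $K$. If $M\to\infty$,
$\|u\|^2=N$ and $\E(u)/\ETF\to1$, then
$\omega\langle u|L|u\rangle/\ETF\to1/2$ and $D(u)\to0$.}\medskip

The proof is postponed to Step 9.

\subsection{Step 6}

We next bound the Bogoliubov energy in one window. Let $b(z)$ be an LLL Bose
field such that, for $v\in L^2(\C)$, the operators $b(v)=\int\bar vb$ commute
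and $[b(v),b(v)^\dagger]$ is a number between $0$ and $(1+\eta)\|v\|^2$. In a
given state put $\sigma=\langle b^\dagger b\rangle$, $\alpha=\langle b^2\rangle$
and
$$
e_U(\sigma,\alpha)=(2|U|^2-\beta)\sigma+\re\bar U^2\alpha,\qquad
S_x=r^{-2}\int_{|z-x|\leq r}\sigma .
$$
Let $\sigma_x$ and $\alpha_x$ be the corresponding densities of the localized
field $b_x=\Pi(\chi_xb)$.

The gap between Landau levels gives
$\|(1-\Pi)v\|\leq\|(\partial_{\bar z}+z/2)v\|$. Hence $b^\perp=\chi_xb-b_x$
satisfies
$$
\int\langle b^{\perp\dagger}b^\perp\rangle\leq\tfrac14\int|\nabla\chi_x|^2\sigma
\leq Cr^{-2}S_x .
$$
The integrals of $\chi_x^2\langle bb^\dagger\rangle$ and
$\langle b_xb_x^\dagger\rangle$ are at most $C(1+S_x)$. Write
$\chi_x^2\alpha-\alpha_x=\langle(\chi_xb+b_x)b^\perp\rangle$, and similarly for
$\sigma$. Schwarz's inequality then gives
\begin{equation}\label{loc}
\|\chi_x^2\sigma-\sigma_x\|_1+\|\chi_x^2\alpha-\alpha_x\|_1\leq Cr^{-1}(1+S_x).
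\end{equation}

The Bloch components of $b_x$ are $c_k=\pi^{-1}b(\chi_xU_k)$. Since $|U_k|^2$ is
periodic with mean one, $[c_k,c_k^\dagger]\leq\pi^{-2}(1+\eta)(1+C/r)$. By
(\ref{bloch}) and (\ref{st}),
$$
\int e_U(\sigma_x,\alpha_x)=\int_Q\Big(\big\langle
(s_kc_k+t_kc_{-k}^\dagger)^\dagger(s_kc_k+t_kc_{-k}^\dagger)\big\rangle
-|t_k|^2[c_k,c_k^\dagger]\Big)dk .
$$
We drop the positive term and use (\ref{loc}). For every $U\in\A$ this yields
\begin{equation}\label{bog}
\int\chi_x^2\,e_U(\sigma,\alpha)\geq-(1+\eta)\kappa-Cr^{-1}(1+S_x).
\end{equation}

\subsection{Step 7}

We can now prove the lower bound in (\ref{T2}). Fix $\eta$, $r$ and a large $K$,
and let $M,\nu\to\infty$. The symbols $o$ and $O$ may depend on the fixed
parameters.

By (\ref{first}), $\Ex\Delta=o(\ETF)$ and $\Ex n'=O(M)$. The latter implies
$\Ex|1-n/N|\to0$. Thus $u=\sqrt{N/n}\,m$ satisfies $\E(u)/\ETF\to1$ in
probability. (If $m=0$, let $u$ be any function of norm $\sqrt N$.) Since $D(u)$
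is bounded and $D(m)\leq2D(u)+2|1-n/N|$, Lemma 1 gives
\begin{equation}\label{prob}
\Ex D(m)\to0,\qquad\Ex\big(\tfrac12-\omega\ell/\ETF\big)_+^2\to0 .
\end{equation}

Take $\eps=M^{-1/2}$ in (\ref{master}), so that its last term is $o(gN)$, and
insert $1=\int\chi_x^2dx$ in the integral. On windows with $|x|^2>KM$ we have
$V\geq0$ and $Z\geq0$. By (\ref{tail}), these windows contribute at least
$-C\eta^{-1}K^{-1/4}gN$.

On the other windows we make three replacements. First, we replace $Z$ by
$2|m|^2\sigma$. By (\ref{Z}), (\ref{Y}) and (\ref{m}), the loss is
$O(g\sqrt{NM})=o(gN)$.

Second, we replace $V$ by $-g\beta\rho(x)$. Since $(\frac12-2)\ETF/N=-\mu$,
(\ref{gptf}) and (\ref{prob}) show that on these windows
$$
V(z)\geq\omega|x|^2-\mu-\omega M\varsigma\geq-g\beta\rho(x)-\omega M\varsigma,
$$
where $\varsigma\geq0$ is independent of $x$ and $z$, and
$\Ex\varsigma^2\to0$. By (\ref{Y}), the loss is $o(\omega M^2)=o(gN)$.

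Third, we replace $m$ by $\sqrt{\rho(x)}\,U$, where $U$ attains the minimum in
$D(m)$. We have $|m^2-\rho U^2|\leq|m-\sqrt\rho\,U|(|m|+C\sqrt\nu)$. By
H\"older's inequality, (\ref{Y}) and (\ref{m}), the loss is
$$
O\big(g\,(N\,\Ex D(m))^{1/2}(N\nu)^{1/4}M^{1/4}\big)=o(gN).
$$

What is left in each window is $g\rho(x)\int\chi_x^2e_U(\sigma,\alpha)$. We apply
(\ref{bog}) and use $\Ex S_x\leq C/\eta$ and $\int\rho=N$. This gives
$$
\liminf\frac{E_0-\EGP}{gN}\geq-(1+\eta)\kappa-\frac C\eta\big(r^{-1}+K^{-1/4}\big).
$$
Letting $r,K\to\infty$ and then $\eta\to0$ proves the lower bound.

\subsection{Step 8}

For the upper bound we patch together local Bogoliubov states. Fix $r$ and
$0<\theta<1$. Constants may now depend on $\theta$. Put $w_k=\theta t_k/s_k$, and
for $U\in\A$ consider the canonical LLL field
$$
b^U(z)=\frac1\pi\int_QU_k(z)\,\frac{\xi_k-w_k\xi_{-k}^\dagger}{\sqrt{1-|w_k|^2}}\,dk,
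\qquad[\xi_k,\xi_{k'}^\dagger]=\delta(k-k'),
$$
in the vacuum of the $\xi_k$. Its two-point functions are kernels of bounded
operators, and its densities $\sigma^U$, $\alpha^U$ are bounded. The function
$e_U(\sigma^U,\alpha^U)$ is periodic. By (\ref{st}) its mean is
\begin{equation}\label{mean}
\frac1{\pi^2}\int_Q\frac{A_k|w_k|^2-\re B_kw_k}{1-|w_k|^2}\,dk
=\frac1{\pi^2}\int_Q|t_k|^2\Big(\frac{(1-\theta)^2}{1-|w_k|^2}-1\Big)dk
\leq-\theta\kappa .
\end{equation}

Given a measurable choice $x\mapsto U^x\in\A$, let $b_x=\Pi(\chi_xb^{U^x})$ and
define
$$
\gamma(z,z')=\int_{\rho(x)>0}\langle b_x^\dagger(z')b_x(z)\rangle dx,\qquad
\alpha(z,z')=\int_{\rho(x)>0}\langle b_x(z)b_x(z')\rangle dx .
$$
Since $\int\|\Pi\chi_xv\|^2dx\leq\|v\|^2$, the operator norms of $\gamma$ and
$\alpha$ are bounded by $C$. For the same reason the positivity condition
$$
\langle v|\gamma|v\rangle+\langle v'|1+\gamma|v'\rangle
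+2\re\langle v\otimes v'|\alpha\rangle\geq0,\qquad v,v'\in\Hh,
$$
is inherited from the fields $b^{U^x}$. It implies
$\alpha\alpha^\dagger\leq C\gamma$. The density of $b_x$ obeys
$\sigma_x(z)\leq C\int|\Pi(z,z')|^2\chi_x(z')^2dz'$. So for $M\geq r^2$ the
diagonals $\sigma(z)=\gamma(z,z)$ and $\alpha(z)=\alpha(z,z)$ satisfy
\begin{equation}\label{mom}
|\alpha(z)|^2\leq C\sigma(z)\leq C,\qquad
\int|z|^{2j}\sigma\leq CM^{j+1}\quad(j=0,1,2).
\end{equation}

A pair $(\gamma,\alpha)$ with $\gamma$ of trace class, $\alpha$ symmetric, and
the above positivity property is the covariance of a quasi-free state on Fock
space \cite{BBKM}. Let $\Gamma_v$ be this state, displaced so that
$\langle\psi\rangle=v$. In $\Gamma_v$, Wick's theorem and (\ref{mom}) give
\begin{equation}\label{wick}
\langle I\rangle=\int\big(\tfrac12|v|^4+2|v|^2\sigma+\re\bar v^2\alpha\big)+O(M).
\end{equation}

Suppose now that $u\in\Hh$ satisfies
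\begin{equation}\label{close}
\int|u|^4\leq CN\nu,\qquad
\int_{\rho(x)>0}\int\chi_x^2\,|u-\sqrt{\rho(x)}\,U^x|^2dz\,dx=o(N).
\end{equation}
We claim that
\begin{equation}\label{quad}
\mathcal Q:=\Tr(\omega L-\mu)\gamma+g\int\big(2|u|^2\sigma+\re\bar u^2\alpha\big)
\leq gN\big(-\theta\kappa+Cr^{-1/2}+o(1)\big).
\end{equation}
Indeed, $\sigma_x$ has Gaussian decay outside the window, so the trace equals
$-g\beta\int\rho(x)\int\sigma_x\,dz\,dx+O(\omega M^{3/2})$. Next replace
$\sigma_x$ and $\alpha_x$ by $\chi_x^2\sigma^{U^x}$ and $\chi_x^2\alpha^{U^x}$.
By (\ref{loc}) this changes the trace by at most $CgN/r$. It changes $\sigma$
and $\alpha$ by at most $CM/r$ in $L^1$ and $C$ in $L^\infty$. The second term of
$\mathcal Q$ therefore changes by at most
$Cg(N\nu)^{1/2}(M/r)^{1/2}=CgNr^{-1/2}$. Finally, replacing $u$ by
$\sqrt{\rho(x)}\,U^x$ costs $o(gN)$, and (\ref{mean}) yields (\ref{quad}).

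Let $u$ be a GP minimizer. By Lemma 1 we can choose the $U^x$ so that
(\ref{close}) holds. It remains to pass to a fixed particle number. Let $\Nn$ be
the number operator, $G=\EGP-E_0\geq0$, $T=\omega L-\EGP/N$, and
$$
\mathbb K=N^{-1}(\Nn-1)\sum\nolimits_iT_i+gI .
$$
In an $n$-particle state,
$$
\langle\mathbb K\rangle=\frac{n(n-1)}{N^2}
\Big[N\langle T_1\rangle+\frac{gN^2}2\langle\delta_{12}\rangle\Big].
$$
The bracket is always at least $-\EGP$. For $n\geq N$ it is at least $-G$, as one
sees by tracing out $n-N$ particles. Hence in any state
\begin{equation}\label{canon}
\langle\mathbb K\rangle\geq-G\,\langle\Nn^2\rangle/N^2-\EGP\,{\rm Prob}(\Nn<N).
\end{equation}

We use the state $\Gamma_v$ with $v=\sqrt a\,u$ and a fixed $a>1$. By Wick's
theorem,
$$
\Big\langle(\Nn-1)\sum T_i\Big\rangle-\langle\Nn\rangle\Big\langle\sum T_i\Big\rangle
=2\re\langle Tv|\gamma v+\alpha\bar v\rangle+\Tr T(\gamma^2+\alpha\alpha^\dagger).
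$$
We have $\langle v|\,|T|\,|v\rangle=O(\omega MN)$,
$\Tr|T|\gamma=O(\omega M^2)$ and $\gamma^2+\alpha\alpha^\dagger\leq C\gamma$. By
Schwarz's inequality the right side is $O(\omega NM^{3/2})=o(gN^2)$. The same
formula with $T=1$ shows that $\Nn$ has variance $O(N)$. Its mean is $aN+O(M)$,
so the last term in (\ref{canon}) is $O(g\nu)=o(gN)$.

Now evaluate $\langle\mathbb K\rangle$ with (\ref{wick}). The terms proportional
to $a^2$ cancel, since $\E(u)=\EGP$. Those proportional to $a$ form
$\mathcal Q$, with $\mu$ replaced by $(2\EGP-\omega\langle u|L|u\rangle)/N$. By
Lemma 1 this number is $\mu(1+o(1))$. All other terms are $o(gN)$. Thus
(\ref{canon}) becomes
$$
a\mathcal Q+o(gN)\geq-(a^2+o(1))\,G .
$$
Insert (\ref{quad}), let $r\to\infty$, and then let $\theta,a\to1$. This gives
$\liminf G/gN\geq\kappa$, which is the upper bound in (\ref{T2}).

\subsection{Step 9}

We still have to prove Lemma 1. It will follow by compactness from a
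classification of exact solutions. For periodic states such a classification is
given in \cite{Ch}, also by means of Eisenstein integers. Here periodicity is
part of the conclusion. Let $\phi_1$ be the Schwartz function with
$\hat\phi_1(p)=e^{-|p|^2}(e^{i\sqrt3|p|^2}-1)$. The zeros of $\hat\phi_1$ are the
points with $|p|^2\in d^2\Z$.

\medskip\noindent{\bf Lemma 2.} {\it Let $u$ be an LLL function of polynomial
growth. If $\phi_0*|u|^2$ is a constant $c$ and $\phi_1*|u|^2=0$, then
$u=\sqrt c\,U$ for some $U\in\A$.}\medskip

{\it Proof.} Since $\phi_0\geq0$ and $\phi_0(0)>0$, the mean value inequality for
analytic functions gives $|u|^2\leq Cc$. We may assume $c>0$.

We first define $W$ for bounded $u$. For a Schwartz function $\phi$, the kernel
of $\int\phi(p)T_p\Pi\,dp$ has modulus
$$
\frac1\pi\Big|\int\phi(p)\,e^{-|z-z'-p|^2/2+i\im((z+z')\bar p)}dp\Big|,
$$
which decays rapidly in both $z-z'$ and $z+z'$. Integrating this kernel against
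$\bar u(z)u(z')$ defines $W$ as a tempered distribution. The functions
$\Pi(1_{|z|\leq R}\,u)\in\Hh$ converge to $u$ boundedly and pointwise. Hence both
identities (\ref{dual}) remain true for distributions, the second one jointly in
$s$ and $p$.

The hypothesis on $\phi_1$ says that $e^{\pm i\sqrt3|p|^2}W=W$. So the support
$\Sigma$ of $W$ lies in $\{|p|^2\in d^2\Z\}$. Moreover, $W(s+q)W(s-q)$ is
unchanged under multiplication by
$$
e^{i\sqrt3(|s+q|^2-|s-q|^2)}=e^{4i\sqrt3\re(q\bar s)} .
$$
By (\ref{dual}), $W(s+p)W(s-p)$ is then invariant under
$p\mapsto p\pm2i\sqrt3\,s$. For the support this means that
$$
p,q\in\Sigma\quad\Longrightarrow\quad p\pm i\sqrt3\,(p+q)\in\Sigma .
$$
The squared moduli of these two points are
$4|p|^2+3|q|^2+6\re p\bar q\pm2\sqrt3\im p\bar q$. Therefore the numbers
$j_\pm=d^{-2}(6\re p\bar q\pm2\sqrt3\im p\bar q)$ are integers. With
$\tau=e^{i\pi/3}$,
$$
6\,p\bar q/d^2=j_+\tau+j_-\bar\tau\in\Z[\tau].
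$$
The norm of this Eisenstein integer is $36|p|^2|q|^2/d^4$, a multiple of $36$. In
$\Z[\tau]$ the prime $2$ is inert and $3$ is ramified, so an element with such a
norm is divisible by $6$. Thus $p\bar q\in d^2\Z[\tau]$ for all $p,q\in\Sigma$.

It follows that all elements of the $\Z[\tau]$-module generated by $\Sigma$ have
squared modulus in $d^2\Z$. This module is discrete and invariant under rotation
by $\pi/3$. So $\Sigma$ lies in a triangular lattice $p_0\Z[\tau]$ with
$|p_0|^2=jd^2$ for some integer $j\geq1$. The bounded function $|u|^2$ has its
spectrum in this lattice. It is therefore periodic under the dual lattice
$j^{-1}p_0\Z[\tau]$, whose cell has area $\pi/j$.

Finally, $\nabla^2\ln|u|=2\pi\sum_{\rm zeros}\delta-2$. Integrating over a cell
shows that it contains $1/j$ zeros, so $j=1$. Hence $u$ has the same zeros as
some $U\in\A$. The quotient $u/U$ is entire with periodic modulus, so it is
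constant, and its squared modulus is the mean $c$ of $|u|^2$. \hfill$\square$

\medskip{\it Proof of Lemma 1.} The last two integrals in (\ref{ident}) are
$o(N\nu)$. Hence $\frac g2\int|u|^4=\frac12\ETF(1+o(1))$, which proves the first
assertion.

Put $v=u/\sqrt\nu$ and $\rho_*=\rho/\nu$. Then $\int|v|^4\leq CM$, and $\rho_*$
is bounded with Lipschitz constant $O(M^{-1/2})$. The function $\hat\phi_1$
vanishes at infinity and at the zeros of $h_1$. So
$|\hat\phi_1|^2\leq\eps+C_\eps h_1$ for every $\eps>0$, and
$$
P=\big|\phi_0*|v|^2-\rho_*\big|^2+\big|\phi_1*|v|^2\big|^2
$$
satisfies $\int P\leq\delta^2M$ with $0<\delta\to0$.

Fix $S>0$. Call $x$ good if the integrals of $|v|^4$ and $P$ against
$(1+|z-x|)^{-3}$ are at most $S$ and $\delta$, respectively. The other points
have measure at most $CM(S^{-1}+\delta)$. Along any sequence of good points, the
functions $T_{-x}v$ obey a common polynomial bound. By Montel's theorem a
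subsequence converges locally uniformly, and we may assume that $\rho_*(x)\to c$.
The limit satisfies the hypotheses of Lemma 2. Hence the minimum in (\ref{D}) is
$o(\nu)$, uniformly over good points.

As a function of $x$, that minimum has $L^2$ norm at most $C\nu\sqrt M$. So the
remaining points contribute at most $C(S^{-1}+\delta)^{1/2}$ to $D(u)$. Since $S$
is arbitrary, $D(u)\to0$. \hfill$\square$

\medskip This completes the proof of Theorem 2.

\section{The Yrast Line}\label{sec:yrast}

To prove Theorem 3, fix $g$ and choose $\omega$ so that $\omega L=\ETF/2$. Then
$M$ is a constant multiple of $L/N$, and the hypothesis reads
$1\ll\nu\ll\sqrt N\ll M$. At the point $(N,L)$ we have
\begin{equation}\label{deriv}
g\ITF=\ETF-\omega L,\qquad g\,\partial_N\ITF=\mu,\qquad g\,\partial_L\ITF=-\omega .
\end{equation}
The lower bound follows from $gI_0(N,L)\geq E_0-\omega L$, (\ref{T2}) and
(\ref{gptf}), because $\omega N=g\nu^2=o(gN)$.

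For the upper bound we use the monotonicity
\begin{equation}\label{mono}
I_0(N,L)\leq I_0(n,l)\qquad\text{for }n\geq N,\ l\leq L .
\end{equation}
It holds because multiplication by $z_1+\dots+z_N$ commutes with $I$ and raises
$\Lt$ by one, while tracing out particles increases neither $\Lt$ nor the
expectation of $I$.

Construct $\gamma$ and $\alpha$ as in Step 8, with the same $U$ in all windows.
Fix $\eps>0$, and let $u$ be the trial function in (\ref{trial}), built from this
$U$, with
$$
N'=N-\Tr\gamma+\eps M,\qquad L'=L-\Tr L\gamma-\eps M^2 .
$$
The relative changes from $N$ and $L$ are $O(1/\nu)$. Hence
$\|u-\sqrt\rho\,U\|^2=o(N)$, and (\ref{close}) holds. In the state $\Gamma_u$ we
have $\langle\Nn\rangle=N+\eps M$ and $\langle\Lt\rangle=L-\eps M^2$. The error
term in (\ref{trial}) is $O(\nu^2)=o(N)$. Expanding $\ITF(N',L')$ by means of
(\ref{deriv}) and using (\ref{wick}), we get
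\begin{equation}\label{Iup}
\langle I\rangle\leq\ITF(N,L)+\mathcal Q/g+C\eps N+o(N).
\end{equation}

We claim that $\Nn$, $\Lt$ and $I$ have variances $O(N)$, $O(M^2N)$ and
$O(\nu^2N)$. The first bound was shown in Step 8. By Wick's theorem the second
variance is at most $C(\|Lu\|^2+\Tr L^2\gamma)$. This is $O(M^2N)$ by
$L^2\leq\Pi|z|^4\Pi$, (\ref{mom}), and the Gaussian decay of $u$ outside a disc
of area $O(M)$.

For the third, write $I-\langle I\rangle$ as a finite sum of terms
$\int F(z)\,\mathcal M(z)\,dz$. Here $\mathcal M$ is a monomial of degree
$1\leq j\leq4$ in $\psi-u$ and its adjoint, Wick ordered with respect to
$\Gamma_u$. The second moment of such a term is a sum of integrals
$$
\iint\bar F(z)F(z')\prod_{i=1}^jK_i(z,z')\,dz\,dz',
$$
where each $K_i$ is one of $\gamma$, $\Pi+\gamma$, $\alpha$, or a complex
conjugate of these. Being kernels of bounded operators in the LLL, the $K_i$ are
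bounded, and square integrable in either variable uniformly in the other. Their
product is therefore the kernel of a bounded operator, by Schur's test if
$j\geq2$. For $j\leq3$ we have $|F|\leq C(\nu|u|+\sqrt\sigma)$ by (\ref{trial})
and (\ref{mom}), which gives $O(\nu^2N)$. For $j=4$ the function $F$ is constant,
and at least two of the $K_i$ are $\gamma$, $\alpha$ or their conjugates. This
gives $O(\Tr\gamma)=O(M)$, and the claim is proved.

The three operators commute. By Chebyshev's inequality they have a joint
eigenvalue $(n,l,\iota)$ that lies within two standard deviations of each mean.
Since $\sqrt N\ll M$, we have $n\geq N$ and $l\leq L$. Since $\nu\ll\sqrt N$, we
have $\iota\leq\langle I\rangle+o(N)$. By (\ref{mono}), (\ref{Iup}) and
(\ref{quad}),
$$
I_0(N,L)\leq\ITF(N,L)+N\big(-\theta\kappa+Cr^{-1/2}+C\eps+o(1)\big).
$$
Letting $\eps\to0$, $r\to\infty$ and $\theta\to1$ proves (\ref{T3}).

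\section{Conclusion}

For bosons with contact interaction in the lowest Landau level, GP theory gives
the energy per particle with an error $O(g)$, for any number of particles and
vortices. With many vortices and many particles per vortex, the correction is
$-\kappa g$, the Bogoliubov energy of the triangular lattice. The same constant
gives the second term of the yrast line for $N^{3/2}\ll L\ll N^2$. The proof
needs only local crystalline order and does not use Bose-Einstein condensation.
Because Lemma 1 rests on compactness, we obtain no rate for the remainders in
(\ref{T2}) and (\ref{T3}).

\begin{thebibliography}{99}

\bibitem{LeS} M. Lewin and R. Seiringer, J. Stat. Phys. {\bf 137}, 1040 (2009).

\bibitem{Coo} N. R. Cooper, Adv. Phys. {\bf 57}, 539 (2008).

\bibitem{LSY} E. H. Lieb, R. Seiringer, and J. Yngvason, Phys. Rev. A {\bf 79},
063626 (2009); arXiv:0904.1750.

\bibitem{NR} D.-T. Nguyen and N. Rougerie, {\it Thomas-Fermi profile of a fast
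rotating Bose-Einstein condensate}, arXiv:2201.04418.

\bibitem{ABN} A. Aftalion, X. Blanc, and F. Nier, J. Funct. Anal. {\bf 241}, 661
(2006).

\bibitem{OAI} OpenAI, {\it An atomic certificate for triangular-lattice universal
optimality}, preprint, September 26, 2026, github.com/openai/math.

\bibitem{DS1} G. Di Fratta and V. V. Slastikov, {\it The triangular Abrikosov
constant and the Thomas--Fermi $\Gamma$-limit of rotating Bose--Einstein
condensates}, arXiv:2611.17543.

\bibitem{Ch} Q. Cheng, {\it The Abrikosov ratio in the lowest Landau level: sharp
values, rigidity, and stability}, arXiv:2612.12459.

\bibitem{DS2} G. Di Fratta and V. V. Slastikov, {\it Vortex crystallization in
rapidly rotating Bose-Einstein condensates: I. Single-crystal selection and bulk
vortex density}, arXiv:2612.25476.

\bibitem{SHM} J. Sinova, C. B. Hanna, and A. H. MacDonald, Phys. Rev. Lett.
{\bf 89}, 030403 (2002).

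\bibitem{KC} M. P. Kwasigroch and N. R. Cooper, Phys. Rev. A {\bf 86}, 063618
(2012).

\bibitem{Se} R. Seiringer, Commun. Math. Phys. {\bf 306}, 565 (2011).

\bibitem{LNSS} M. Lewin, P. T. Nam, S. Serfaty, and J. P. Solovej, Commun. Pure
Appl. Math. {\bf 68}, 413 (2015).

\bibitem{FS} S. Fournais and J. P. Solovej, Ann. Math. {\bf 192}, 893 (2020).

\bibitem{BH} F. G. S. L. Brand\~ao and A. W. Harrow, Commun. Math. Phys.
{\bf 353}, 469 (2017).

\bibitem{Ro} N. Rougerie, {\it Non linear Schr\"odinger limit of bosonic ground
states, again}, arXiv:1901.09561.

\bibitem{El} R. Eldan, Probab. Theory Relat. Fields {\bf 176}, 737 (2020).

\bibitem{Fo} G. B. Folland, {\it Harmonic Analysis in Phase Space} (Princeton
University Press, 1989).

\bibitem{CLY} J. G. Conlon, E. H. Lieb, and H.-T. Yau, Commun. Math. Phys.
{\bf 116}, 417 (1988).

\bibitem{BBKM} V. Bach, S. Breteaux, H. K. Kn\"orr, and E. Menge, J. Math. Phys.
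{\bf 55}, 012101 (2014); P. T. Nam, {\it Bogoliubov theory and bosonic atoms},
arXiv:1109.2875.

\end{thebibliography}

\end{document}
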